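\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lm}{\mathsf{l}}
\newcommand{\rmu}{\mathsf{r}}

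\begin{document}

\title{Gromov-Hausdorff limits of matrix algebras with bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spaces which arise as limits, for matricial quantum
Gromov-Hausdorff distance, of matrix algebras metrized by commutators with a
fixed number of Hermitian matrices, under bounds on curvature, diameter, and
the number of low eigenvalues. Every such sequence has a subsequence
converging to a bundle of matrix algebras over a closed symplectic manifold.
We assume neither commutativity of the limit, nor a Weyl law, nor any
non-collapsing condition. In general several Planck constants of different
orders are present, and they organize the limit into a tower of symplectic
fibrations. Conversely, every closed connected symplectic manifold occurs, with
any Riemannian metric.
\end{abstract}

\maketitle

\section{Introduction}

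A fuzzy space, in the sense of matrix models, is a matrix algebra together with
Hermitian elements $X_1,\dots,X_m$. The derivations $i[X_j,\cdot\,]$ serve as
vector fields, and they determine both a Laplacian $\sum_j[X_j,[X_j,\cdot\,]]$
and a Lipschitz semi-norm. Rieffel's quantum Gromov-Hausdorff distance
\cite{R1,R2} and its matricial version, Kerr's complete distance $\dist_s$
\cite{Ke,KL}, give a meaning to the assertion that fuzzy spaces converge. They
leave open what the limits can be. If arbitrary Lip-norms are allowed there is
little restriction: every Lip-normed unital strong NF algebra is a limit of
finite-dimensional $C^*$-algebras \cite[Sect.\ 3]{Ke} (see \cite{La} for
noncommutative tori). In Riemannian geometry too a structure theory for limits
appears only when curvature is bounded \cite{CFG}. Our aim is to obtain such a
theory for fuzzy spaces.

We say that a sequence of fuzzy spaces has bounded geometry if each iterated
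commutator of the $X_j$ acts as an operator of order one, uniformly along the
sequence, if the diameters are bounded, and if the number of eigenvalues of the
Laplacian in each bounded interval is bounded (Definition~\ref{D-bg}). We prove
that a subsequence then converges for complete distance, and that {\em the
limit is the section algebra of a bundle of matrix algebras over a closed
manifold which admits a symplectic form} (Theorems~\ref{T-structure} and
\ref{T-conv}). Thus noncommutativity survives in the limit only in the form of
a finite matrix fibre. In particular irrational rotation algebras are not
limits of this kind, and neither is the four-sphere or any odd-dimensional
manifold. Together with a converse (Theorem~\ref{T-BT}) this shows that {\em a
compact metric space is a limit of fuzzy spaces of bounded geometry if and only
if it is a closed connected Riemannian manifold admitting a symplectic form}.

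Earlier work mostly starts from a symplectic manifold and produces matrices
\cite{BMS,MM,ILMM,AIK}. Metric convergence was established for coadjoint orbits
in \cite{R2,Ke}. The expectation that, conversely, matrices produce symplectic
manifolds is widespread in the physics literature, where it is known for
instance that the fuzzy four-sphere carries two hidden dimensions \cite{HR}.
The closest work that we know of is that of Ishiki \cite{Is} and Steinacker
\cite{St}, who extract a geometry from quasi-coherent states. In \cite{St} a
symplectic form is obtained, within a semiclassical approximation, from the
assumption that the matrices and their commutators act almost as scalars on
these states. Here no classical space is given in advance, and no relation is
assumed between the size of the matrices, their norms, and the growth of the
spectrum. The main difficulty is that the sequence may then collapse:
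different directions can have Planck constants of different orders, and the
rescaled matrices $X_j/\max_l\|X_l\|$ see only a quotient of the limit.

We first derive finite-dimensionality and a Sobolev inequality from bounded
geometry (Section~\ref{S-bg}), and show that the centre of the limit algebra is
a manifold (Section~\ref{S-limit}). We then study the matrices one frequency
scale at a time (Section~\ref{S-scales}). The central observation is that, at
the largest scale not yet accounted for, the rescaled vertical vector fields
become {\em bounded} derivations of a von Neumann algebra. They are therefore
inner, and the implementing elements turn out to be smooth central elements of
the limit which form a moment map. Iterating gives a tower of symplectic
fibrations (Section~\ref{S-tower}). Convergence is proved in
Section~\ref{S-conv} and the converse in Section~\ref{S-BT}.

\section{Bounded geometry}\label{S-bg}

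Fix $m\in\mathbb{N}$. For each $k\in\mathbb{N}$ let $A_k$ be a full matrix
algebra and let $X_1,\dots,X_m$ be self-adjoint elements of $A_k$. We usually
suppress the index $k$. We write $\tau$ for the tracial state, $\|\cdot\|_p$
for the associated $L^p$ norms, and $\Tr$ for the trace of operators on the
Hilbert space $L^2(A_k,\tau)$. Set
$$ \delta_j=i[X_j,\cdot\,],\qquad \Delta=-\sum_j\delta_j^2,\qquad
\Lambda=(1+\Delta)^{1/2},\qquad
L(a)=\sup_{c\in\R^m,\,|c|\le1}\Big\|\sum_jc_j\delta_ja\Big\| . $$
Let $\ff$ be the free real Lie algebra on $Y_1,\dots,Y_m$ and let
$Y\mapsto\delta_Y$ be the homomorphism sending $Y_j$ to $\delta_j$. The
automorphisms $\alpha^Y_t=\exp(t\delta_Y)$ will be called {\em flows}, and we
write $\alpha^j$ for $\alpha^{Y_j}$. Constants implied by the symbol $\lesssim$
never depend on $k$.

\begin{definition}\label{D-bg}
The sequence has {\em bounded geometry} if
\begin{enumerate}
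\item[(1)] for each $Y\in\ff$ there is a $C_Y$ with
$\|\delta_Ya\|_2\le C_Y\|\Lambda a\|_2$ for all $k$ and $a\in A_k$,
\item[(2)] there is a $C$ with $\|a-\tau(a)\|\le CL(a)$ for all $k$ and
self-adjoint $a\in A_k$, and
\item[(3)] for each $\lambda>0$ the number of eigenvalues of $\Delta$ in
$[0,\lambda]$, counted with multiplicity, is bounded in $k$.
\end{enumerate}
\end{definition}

For an orthonormal frame on a Riemannian manifold the analogue of (1) bounds
the structure functions and their derivatives, and hence the curvature and its
derivatives. Condition (2) says that the Lip-normed algebras $(A_k,L)$ have
bounded diameter. Condition (3) is needed if the spectra are to converge to a
discrete spectrum, and it prescribes no rate of growth.

\begin{example}
Let the $iX_j$ be the images of a basis of the Lie algebra of a compact
connected Lie group under any sequence of irreducible representations. Then (1)
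is clear, (2) follows by averaging over the group, and (3) holds because an
irreducible representation $V$ occurs in $A_k$ at most $\dim V$ times. For
$SU(2)\times SU(2)$ with spins $k^2$ and $k$, the number of eigenvalues of
$\Lambda$ below $\lambda$ has order $\lambda^4$ for $\lambda\le k$ and order
$k^2\lambda^2$ for $k\le\lambda\le k^2$. The limit is $S^2\times S^2$, while the
rescaled matrices see only the first factor. If the second spin is kept fixed
the limit is a matrix algebra over $C(S^2)$.
\end{example}

Until the end of Section~\ref{S-conv} we assume bounded geometry. If $\gamma$
is a centred Gaussian variable of variance $2u$ then
$\exp(u\delta_j^2)=\E\,\alpha^j_\gamma$. By the Lie product formula,
$e^{-t\Delta}$ is therefore an average of inner automorphisms. The same is then
true of $R_t=(1+t\Delta)^{-1}$. We will often use the identity
\begin{equation}\label{E-duhamel}
\alpha^Y_t\delta_Z\alpha^Y_{-t}-\delta_Z
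=\int_0^t\alpha^Y_u\delta_{[Y,Z]}\alpha^Y_{-u}\,du .
\end{equation}

\begin{lemma}\label{L-sobolev}
Let $s\in\mathbb{N}$. For a word $I$ in $1,\dots,m$ write $\delta_I$ for the
corresponding product. Then $\|\Lambda^sa\|_2$ is uniformly equivalent to
$\|a\|_{(s)}=\sum_{|I|\le s}\|\delta_Ia\|_2$, and it dominates
$\|\delta_{Z_1}\cdots\delta_{Z_s}a\|_2$ for any $Z_1,\dots,Z_s\in\ff$. Moreover
$\|\Lambda^s\alpha^Y_ta\|_2\le e^{C|t|}\|\Lambda^sa\|_2$, with $C$ depending only
on $s$ and $Y$.
\end{lemma}

\begin{proof}
Reordering a product of $s$ derivations $\delta_Z$ changes it by products of
$s-1$ of them. Moving each factor in turn to the left and applying (1), we get
by induction $\|\delta_{Z_1}\cdots\delta_{Z_s}a\|_2\lesssim\|a\|_{(s)}$. The
operator $\sum_{|I|=s}\delta_I^*\delta_I-\Delta^s$ is a combination of products
of $2s-1$ derivations, so its quadratic form is
$O(\|a\|_{(s)}\|a\|_{(s-1)})$. This gives the equivalence of norms by induction.
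Likewise the form of $[\Lambda^{2s},\delta_Y]$ is $O(\|\Lambda^sa\|_2^2)$, and
Gronwall's inequality gives the last assertion.
\end{proof}

Put $\theta_s=\alpha^1_{s_1}\cdots\alpha^m_{s_m}$. By \eqref{E-duhamel} and the
lemma we have, for $s$ in a bounded subset of $\R^m$,
\begin{equation}\label{E-theta}
\|(\partial_j\theta_s-\delta_j\theta_s)a\|_2\lesssim|s|\,\|\Lambda a\|_2 .
\end{equation}
Our first estimate combines an entropy bound with a form of the diamagnetic
inequality.

\begin{proposition}\label{P-trace}
There is a $d$ such that $\Tr e^{-t\Delta}\lesssim t^{-d}$ for $0<t\le1$.
\end{proposition}

\begin{proof}
Put $h(t)=\Tr e^{-t\Delta}$, $\varrho=e^{-t\Delta}/h(t)$, $r=t^{-1/2}$, and
$D=t\Tr(\varrho\Delta)=-th'(t)/h(t)$. Take a real
$g\in C_c^\infty((-\pi,\pi)^m)$ with $\int g^2=1$, and for $l\in\mathbb{Z}^m$ set
$$ F_l=(2\pi)^{-m/2}\int g(s)e^{-il\cdot s}\theta_{s/r}\,ds,\qquad
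H_l=-\sum_j(\delta_j-irl_j)^2 . $$
Parseval's identity gives $\sum_lF_l^*F_l=1$ and
$\sum_l\|\delta_jF_la\|_2^2\lesssim\|\Lambda a\|_2^2$. Integrating by parts and
using \eqref{E-theta}, it also gives
$$ \sum_l\|(\delta_j-irl_j)F_la\|_2^2\lesssim
r^2\|a\|_2^2+r^{-2}\|\Lambda a\|_2^2 . $$
Write $F_l\varrho F_l^*=p_l\varrho_l$ with $\Tr\varrho_l=1$. It follows that
$\sum p_l|l|^2\lesssim1+D$ and $\sum p_l\,t\Tr(\varrho_lH_l)\lesssim1+tD$.

The Lie product formula expresses $e^{-tH_l}$ by the same averages of inner
automorphisms as $e^{-t\Delta}$, with scalars of modulus one inserted. The trace
of an inner automorphism of a matrix algebra is non-negative, so
$\Tr e^{-tH_l}\le h(t)$.

The von Neumann entropy of $\varrho$ is $S(\varrho)=\log h(t)+D$. Entropy is
preserved by the isometry $a\mapsto(F_la)_l$ and does not decrease when we pass
to the block diagonal. With the Gibbs variational inequality
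$S(\varrho_l)\le t\Tr(\varrho_lH_l)+\log\Tr e^{-tH_l}$ we obtain
\begin{align*}
\log h(t)+D&\le-\sum p_l\log p_l+\sum p_lS(\varrho_l)\\
&\le\tfrac m2\log(1+D)+C(1+tD)+\log h(t).
\end{align*}
Hence there are $d$ and $t_0$, independent of $k$, with $D\le d$ for $t\le t_0$.
Then $h(t)\le(t_0/t)^dh(t_0)$ for $t\le t_0$. By Markov's inequality $h(t_0)$ is
at most twice the number of eigenvalues in $[0,2d/t_0]$, which is bounded by
(3).
\end{proof}

\begin{proposition}\label{P-embed}
There is a $\kappa\in\mathbb{N}$ such that
\begin{enumerate}
\item[(i)] $\|a\|\lesssim\|\Lambda^\kappa a\|_2$ for all $a$, and
\item[(ii)] $\|R_t^\kappa a-a\|\lesssim t^{1/4}L(a)$ for self-adjoint $a$ and
$0<t\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\kappa$ so that $\Tr\Lambda^{-2\kappa}$ is bounded. Let $\Phi$ be the
positive linear map from operators on $L^2(A_k)$ to $A_k$ which sends the
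rank-one operator $|x\rangle\langle x|$ to $xx^*$. Put
$z=\Phi(\Lambda^{-2\kappa})$, so that $z\ge1$ and $\tau(z)=\Tr\Lambda^{-2\kappa}$.
By Lemma~\ref{L-sobolev} we have $e^{-C|t|}z\le\alpha^j_t(z)\le e^{C|t|}z$. Since
the logarithm is operator monotone, $L(\log z)\lesssim1$. So by (2)
$$ \log z\le\tau(\log z)+C'\le\log\tau(z)+C' , $$
and $\|z\|$ is bounded. Applying $\Phi$ to
$|a\rangle\langle a|\le\|\Lambda^\kappa a\|_2^2\,\Lambda^{-2\kappa}$ gives (i).

For (ii) let $p=4\kappa$ and $y=R_ta-a$, so that $y=-t\Delta(y+a)$. The form
$(u,v)=\sum_{l=0}^{p-2}\tau(uy^lvy^{p-2-l})$ on self-adjoint elements is positive
semidefinite, because $x\mapsto x^{p-1}$ is increasing on $\R$. Thus
$$ \|y\|_p^p=-t\sum_j(\delta_jy+\delta_ja,\delta_jy)
\le\frac t4\sum_j(\delta_ja,\delta_ja)\lesssim tL(a)^2\|y\|_p^{p-2} , $$
that is, $\|R_ta-a\|_p\lesssim t^{1/2}L(a)$. By (i) the map $R_t^\kappa$ has norm
$O(t^{-\kappa/2})$ from $L^2$ to $L^\infty$, and so by interpolation it has norm
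$O(t^{-1/4})$ from $L^p$ to $L^\infty$. Since $R_t=R_{t/2}(1+R_t)/2$, we get
$\|R_t^\kappa a-R_{t/2}^\kappa a\|\lesssim t^{1/4}L(a)$. Now sum over
$t,t/2,t/4,\dots$.
\end{proof}

\section{The limit algebra and its centre}\label{S-limit}

We fix a free ultrafilter on $\mathbb{N}$. Until Section~\ref{S-BT} all limits in
$k$ are taken along it, and ``most $k$'' refers to it. Let $\bH$ be the
ultraproduct of the Hilbert spaces $L^2(A_k)$ and $\bM$ the tracial ultraproduct
of the $A_k$. The subspace $L^2(\bM)$ of $\bH$ contains the class of every
sequence which is bounded in $L^4$.

Call a sequence $(a_k)$ {\em smooth} if $\sup_k\|\Lambda^sa_k\|_2<\infty$ for
every $s$. By Lemma~\ref{L-sobolev} and Proposition~\ref{P-embed} the smooth
sequences form a $^*$-algebra. It is closed under smooth functional calculus of
self-adjoint elements, since $\|\delta_I(e^{ita_k})\|$ grows polynomially in
$t$. If a smooth sequence tends to zero in $L^2$ then by interpolation all of
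its derivatives tend to zero in norm. Let $\cA$ be the quotient by these null
sequences. It embeds in both $\bM$ and the $C^*$-algebra ultraproduct, and
functional calculus shows that the two norms agree on it. We write $A$ for the
norm closure of $\cA$ and $M$ for its weak closure in $\bM$. The algebra $A$
acts on $\bH$ by left and right multiplications $\lm_a$ and $\rmu_a$.

The derivations and flows pass to $\cA$. By (3), the limits of the eigenvectors
whose eigenvalues stay bounded form an orthonormal basis of $L^2(M)$. Thus
$\Delta$ defines a self-adjoint operator on $L^2(M)$ with compact resolvent, and
truncating eigenvector expansions shows that $\cA$ is the intersection of the
domains of its powers. In particular $\cA$ is a Fr\'echet space whose bounded
sets are precompact, and the flows act smoothly on it. They extend to
trace-preserving automorphisms of $M$, and we write $\cF$ for the group they
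generate. For self-adjoint $a\in M$ put
$$ L(a)=\sup\Big\{\|\alpha^Y_ta-a\|/|t| : t\neq0,\ Y=\sum c_jY_j,\ |c|\le1\Big\}. $$

\begin{lemma}\label{L-lip}
The set of self-adjoint $a\in M$ with $L(a)\le1$ and $\tau(a)=0$ is a norm
compact subset of $A$. In particular $(A,L)$ is a Lip-normed unital
$C^*$-algebra.
\end{lemma}

\begin{proof}
Such an $a$ lies in the domain of the generator of each $\alpha^j$. The
intersection of these domains in $L^2(M)$ is the domain of $\Lambda$, since
$\|\Delta^{1/2}Px\|_2^2=\sum_j\langle\delta_jPx,\delta_jx\rangle$ for every
finite-rank spectral projection $P$ of $\Delta$. So the proof of
Proposition~\ref{P-embed}(ii) applies to $a$. By (2) the kernel of $\Delta$
consists of the scalars, whence $\|a\|_2\lesssim1$. Finally $R_t^\kappa$ is a
compact map from $L^2(M)$ to $A$. The last assertion follows by
\cite[Thm.\ 4.5]{R1}.
\end{proof}

\begin{definition}
A {\em base} is the spectrum $B$ of the norm closure of an $\cF$-invariant
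unital $^*$-subalgebra of the centre of $\cA$.
\end{definition}

The trace gives an invariant probability measure of full support on a base $B$,
so that $L^\infty(B)\subset M$. We write the action of $\theta\in\cF$ on $B$ as
$(\theta f)(b)=f(b\theta)$. The next proposition is an elementary relative of
Connes's reconstruction theorem \cite{Co}. Its local part follows the proof of
the orbit theorem \cite{Su}.

\begin{proposition}\label{P-manifold}
A base $B$ is a closed connected manifold with $C^\infty(B)=C(B)\cap\cA$, and the
vector fields $\delta_1,\dots,\delta_m$ span every tangent space.
\end{proposition}

\begin{proof}
Put $\cC=C(B)\cap\cA$, and let $T_b$ be the real span of the functionals
$f\mapsto\delta_jf(b)$ on $\cC$. Suppose that $\partial$ is a $^*$-derivation of
$\cC$ with $\|\partial f\|_2\le C\|\Lambda f\|_2$. Taking $f=\chi e^{itg}$ and
letting $t\to\infty$, we find for real $g\in\cC$ that
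\begin{equation}\label{E-pointwise}
|\partial g|^2\le C^2\sum_j|\delta_jg|^2\quad\text{on }B .
\end{equation}
So $\partial$ evaluated at $b$ belongs to $T_b$. This applies to every
$\theta^{-1}\delta_Y\theta$ with $\theta\in\cF$. Hence the open set $U$ on which
$\dim T_b$ takes its largest value $n$ is invariant.

Let $b\in U$. After renumbering we can choose real $f_1,\dots,f_n\in\cC$ such
that $(\delta_if_j(b))_{i,j\le n}$ is invertible. Write $f=(f_1,\dots,f_n)$ and
consider $\theta_s$ for $s\in\R^n\subset\R^m$. By the implicit function theorem
with parameters, every point near $b$ is uniquely of the form $y\theta_s$ with
$s$ small and $f(y)=f(b)$. This identifies a neighbourhood of $b$ with
$Q\times S$, where $Q$ is a ball in $\R^n$, the first projection is $f$, and the
second is $y$. Along a flow line $s$ varies smoothly. The velocity of $y$, as a
functional on $\cC$, then lies in $T_y$ and annihilates $f$, so it vanishes.
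Thus $y$ is locally constant along flow lines.

Fix a non-zero real $\chi\in C_c^\infty(Q)$ and a relatively compact open
neighbourhood $S_0$ of $b$ in $S$. For open $S'\subset S_0$ the functions
$\chi\otimes1_{S'}\in L^\infty(B)$ have uniformly bounded $L$, and disjoint
non-empty sets $S'$ give functions at distance $\|\chi\|$ from one another. By
Lemma~\ref{L-lip} the set $S_0$ is finite. So $U$ is a manifold with charts $f$,
the elements of $\cC$ are smooth on it, and the flows $\alpha^j$ act transitively
on each component. The indicator function of a component has $L=0$. Hence $U$ is
connected and has full measure.

For $b'\in U$ let $d(b')$ be the infimum of $\sum|t_i|$ over all expressions
$b'=b\alpha^{j_1}_{t_1}\cdots\alpha^{j_l}_{t_l}$. The function $d$ is continuous
and $L(\min(d,R))\le\sqrt m$ for all $R$, so $d$ is bounded by
Lemma~\ref{L-lip}. Thus any $b'\in B$ is a limit of points $b\theta_i$, where the
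$\theta_i^{\pm1}$ are uniformly bounded for each Sobolev norm. We may assume that
$\theta_i^{-1}f$ converges in $\cC^n$ to some $g$. By \eqref{E-pointwise},
applied to $\theta_i^{-1}\delta_j\theta_i$, the numbers
$\sum_j|\delta_j(c\cdot\theta_i^{-1}f)|^2(b\theta_i)$ are bounded below uniformly
in $i$ and in unit vectors $c\in\R^n$. So $(\delta_jg_l(b'))$ has rank $n$, and
$U=B$. Functional calculus and partitions of unity now give $\cC=C^\infty(B)$.
\end{proof}

\begin{notation}
For a base $B$ let $\fL(B)=C^\infty(B,\R)\otimes\ff$, with the Lie bracket
$$ [fY,gZ]=fg[Y,Z]+f(\delta_Yg)Z-g(\delta_Zf)Y . $$
An element $W=\sum f_lZ_l$ has a value $W(b)\in\ff$ at each point and defines a
derivation $\delta_W=\sum f_l\delta_{Z_l}$ of $\cA$. We call $W$ {\em vertical}
if $\delta_W$ vanishes on $C^\infty(B)$. The vertical elements form an ideal
$\fV(B)$. Let $q(b)$ be the orthogonal projection of $\R^m$ onto the space of $c$
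such that $\sum c_j\delta_j$ vanishes at $b$. Then $q$ is smooth, the elements
$W_j=\sum_lq_{jl}Y_l$ are vertical, and the kernel of $q(b)$ consists of the
vectors $(\delta_jg(b))_j$ with $g\in C^\infty(B,\R)$.
\end{notation}

\section{Scales}\label{S-scales}

Given a sequence $r=(r_k)$ with $r_k\ge1$, let $\bH_r^\infty\subset\bH$ consist of
the classes of sequences $(x_k)$ such that $(1+\Delta/r_k^2)^sx_k$ is bounded in
$L^2$ for every $s$. Let $\bH_r$ be its closure and put $\bM_r=\bM\cap\bH_r$. The
flows preserve these spaces, and $\bH_1=L^2(M)$.

\begin{lemma}\label{L-fixed}
$\bH_r$ is the space of vectors fixed by all the operators
$(\alpha^j_{t_k})_k$ with $\lim r_kt_k=0$.
\end{lemma}

\begin{proof}
Vectors in $\bH_r^\infty$ are clearly fixed. Let $x=(x_k)$ be a fixed unit
vector. A diagonal argument shows that
$$ \gamma(h)=\lim_k\,\max_j\sup_{|t|\le h/r_k}\|\alpha^j_tx_k-x_k\|_2 $$
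tends to zero with $h$. Let $y_j$ be the average of $\alpha^j_tx_k$ over
$0\le t\le h/r_k$, so that $\|\delta_jy_j\|_2\lesssim r_k/h$. Let $P$ be the
spectral projection of $\Delta$ for $(R^2r_k^2,\infty)$, where $R\ge1$. Then
$$ \|Px_k\|_2^2=\sum_j\langle\delta_j\Delta^{-1}Px_k,\delta_jy_j\rangle
-\sum_j\langle\delta_j^2\Delta^{-1}Px_k,x_k-y_j\rangle . $$
By Lemma~\ref{L-sobolev} the limit of this is $O((Rh)^{-1}+\gamma(h))$. So $x$ is
a limit of the vectors $((1-P)x_k)\in\bH_r^\infty$.
\end{proof}

It follows that $\bM_r$ is a von Neumann algebra with
$L^2(\bM_r)=L^2(\bM)\cap\bH_r$. Let $G$ be the group of automorphisms of $\bM$
generated by the $(\alpha^j_{t_k})_k$ with $\lim t_k=0$ and by the $\Ad u$ for
unitaries $u\in M$. The case $r=1$ of the lemma shows that
\begin{equation}\label{E-fixed}
\text{the fixed-point algebra of $G$ is the centre of $M$.}
\end{equation}

We call $r$ a {\em scale} if $\lim r_k=\infty$. For a scale $r$ the operators
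$(\alpha^Y_{t/r_k})_k$ form a strongly continuous unitary group $e^{itD_Y}$ on
$\bH_r$. The invariant subspace $\bH_r^\infty$ is a core for $D_Y$, which acts on
it as $-i\delta_Y/r_k$. By \eqref{E-duhamel} these groups commute with one
another. They also commute with $\lm_a$ and $\rmu_a$ for $a\in A$, and they act
on $\bM_r$ by automorphisms which commute with $G$.

Given a base $B$, let $\Gamma_r\subset B\times B\times\ff^*$ be the support of
the joint spectral measure on $\bH_r$ of the operators $\lm_f$, $\rmu_f$ and
$D_Y$, for $f\in C(B)$ and $Y\in\ff$. At a point $(b,b',\xi)$ these operators
take the values $f(b)$, $f(b')$ and $\xi(Y)$. We also write $\xi$ for the vector
$(\xi(Y_j))_j\in\R^m$. By (1) we have $|\xi(Y)|\le C_Y|\xi|$ on $\Gamma_r$. The
operator $(1+\Delta/r_k^2)^{-1}$ vanishes on $\bH_r^\perp$ and corresponds on
$\bH_r$ to the function $(1+|\xi|^2)^{-1}$. For $W\in\fL(B)$ we let $D_W$ be the
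operator corresponding to $\xi(W(b))$.

\begin{lemma}\label{L-bounded}
The restriction of the joint spectral measure to $L^2(\bM_r)$ also has support
$\Gamma_r$.
\end{lemma}

\begin{proof}
Let $(b,b',\xi)\in\Gamma_r$ and $0<\epsilon<1$. Let $Q$ be a finite sum of
squares of operators on $L^2(A_k)$ of the form
$$ \lm_{f_k}-f(b),\qquad\rmu_{f_k}-f(b'),\qquad-i\delta_Y/r_k-\xi(Y), $$
where $(f_k)$ is a smooth self-adjoint lift of a real $f\in C^\infty(B)$ and all
of $Y_1,\dots,Y_m$ occur. For most $k$ there is a unit vector $x$ with
$\langle Qx,x\rangle\le\epsilon$. Lemma~\ref{L-sobolev} gives
$$ \pm[[Q,\delta_j],\delta_j]\lesssim1+\Delta/r_k^2\lesssim1+Q . $$
Differentiating in $u$, we deduce that
$\E\,\alpha^j_{-\gamma}(1+Q)\alpha^j_\gamma\le e^{Cu}(1+Q)$ when $\gamma$ is
Gaussian of variance $2u$. By the Lie product formula there is thus a random
automorphism $\alpha$ with $\E\alpha=e^{-\epsilon\Delta}$ and
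$\E\langle Q\alpha x,\alpha x\rangle\le C'\epsilon$.

Take independent copies $\alpha_1,\dots,\alpha_N$ of $\alpha$ and independent
uniform phases $\zeta_i$, and put $y=N^{-1/2}\sum\zeta_i\alpha_i(x)$. Then
$\E\|y\|_2^2=1$, $\E\langle Qy,y\rangle\le C'\epsilon$, and
$$ \E\|y\|_4^4\le\|e^{-\epsilon\Delta}(xx^*)\|_2^2
+\|e^{-\epsilon\Delta}(x^*x)\|_2^2+N^{-1}\|x\|_4^4 . $$
By Proposition~\ref{P-embed}(i) and duality, $e^{-\epsilon\Delta}$ is uniformly
bounded from $L^1$ to $L^2$. So for large $N$ the right side is at most a
constant $C_\epsilon$ independent of $k$. Comparing expectations, some value of
$y$ satisfies
$$ \|y\|_2^2\ge\frac12+\frac{\langle Qy,y\rangle}{4C'\epsilon}
+\frac{\|y\|_4^4}{4C_\epsilon} . $$
The vectors $y/\|y\|_2$ are then bounded in $L^4$, and they define a unit vector
of $L^2(\bM_r)$ on which the form of $Q$ is at most $4C'\epsilon$.
\end{proof}

We say that $B$ is {\em classical} at the scale $r$ if $\lm_f=\rmu_f$ on $\bH_r$
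for all $f\in C(B)$. It is then classical at every smaller scale.

\begin{lemma}\label{L-modulate}
Suppose that $B$ is classical at the scale $r$. Let $g\in C^\infty(B,\R)$ have
the smooth self-adjoint lift $(g_k)$, and put $dg_b(Y)=\delta_Yg(b)$. Then left
multiplication by $(e^{ir_kg_k})$ is a unitary on $\bH_r$ which transforms the
spectral measure by $(b,b,\xi)\mapsto(b,b,\xi+dg_b)$.
\end{lemma}

\begin{proof}
Put $u_s=e^{isr_kg_k}$ for $|s|\le1$, where $s$ may depend on $k$. Since
$\|\delta_Iu_s\|\lesssim r_k^{|I|}$, left multiplication by $u_s$ preserves
$\bH_r^\infty$. It commutes with $\rmu_f$, and hence on $\bH_r$ with $\lm_f$. The
formula
$$ u_{-1}\delta_Y(u_1)=ir_k\int_0^1u_{-s}\,\delta_Y(g_k)\,u_s\,ds $$
now gives $u_{-1}D_Yu_1=D_Y+\lm_{\delta_Yg}$.
\end{proof}

Fix smooth lifts of the entries of $q$, so that the $\delta_{W_j}$ act on each
$A_k$. For $R>0$ let $v_k(R)$ be the norm of the operator
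$$ x\mapsto\big(R^{-1}\delta_{W_j}(1+\Delta/R^2)^{-1}x\big)_j $$
from $L^2(A_k)$ to $L^2(A_k)^m$. This is a continuous function of $R$ which
measures how much vertical frequency there is at the level $R$. For a scale $r$
and a number $R>0$ the spectral theorem gives
\begin{equation}\label{E-v}
\lim_kv_k(Rr_k)=\sup_{(b,b',\xi)\in\Gamma_r}\frac{R\,|q(b)\xi|}{R^2+|\xi|^2} .
\end{equation}
If $B$ is classical at the scale $r$, then Lemma~\ref{L-modulate} allows us to
cancel the component $(1-q(b))\xi$ of any point of $\Gamma_r$. So in that case
\begin{equation}\label{E-half}
|q(b)\xi|=R>0\text{ at some point of }\Gamma_r
\quad\Longrightarrow\quad\lim_kv_k(Rr_k)=\tfrac12 .
\end{equation}
The following criterion will terminate our induction.

\begin{proposition}\label{P-finite}
Suppose that $\lim_kv_k(R)\to0$ as $R\to\infty$. Then $\cA$ is the algebra of
smooth sections of a locally trivial bundle of finite-dimensional $C^*$-algebras
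over $B$.
\end{proposition}

\begin{proof}
Let $E_R$ be the spectral projection of $\Lambda$ on $L^2(M)$ for $[0,R]$. We
first show that for some $R$ the range of $E_R$ generates $L^2(M)$ as a module
over $L^\infty(B)$. If not, then for each $k$ there is a projection $P_k\neq0$ on
$L^2(M)$ which commutes with $L^\infty(B)$ and satisfies $P_kE_k=0$. Put
$p=2m+1$, and choose $r_k$ at which $R^{-p}\|P_kE_R\|$ is at least half of its
supremum. Then $r_k>k$, and $T_k=P_k/\|P_kE_{r_k}\|$ satisfies
\begin{equation}\label{E-T}
\|T_kE_{r_k}\|=1,\qquad\|T_kE_{tr_k}\|\le2t^p\quad\text{for all }t>0 .
\end{equation}
The construction of $\bH_r$ and $\Gamma_r$, Lemma~\ref{L-modulate}, and
\eqref{E-v} apply without change to the constant sequence $M$ in place of
$(A_k)$. For that sequence $B$ is classical at every scale, and our hypothesis
gives $q(b)\xi=0$ on $\Gamma_r$. By \eqref{E-T} the $T_k$ define an operator $T$
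on $\bH_r^\infty$.

Partition $B\times\{\xi\in\R^m:|\xi|\le1\}$ into $O(\epsilon^{-2m})$ Borel cells
of diameter at most $\epsilon$. If a cell meets the spectrum at $(b,\xi)$, then
$\xi=(\delta_jg(b))_j$ for some $g$ in a fixed bounded subset of $C^\infty(B)$.
For a vector $x$ with spectral support in that cell, $e^{-ir_kg}x$ has spectral
support in $\{|\xi|\lesssim\epsilon\}$. Since $T_k$ commutes with $e^{-ir_kg}$,
we get $\|Tx\|\lesssim\epsilon^p\|x\|$ from \eqref{E-T}. Summing over the cells
and letting $\epsilon\to0$, we see that $T$ vanishes on the spectral subspace
$\{|\xi|\le1\}$. This contradicts $\|T_kE_{r_k}\|=1$.

The trace-preserving conditional expectation $\mathcal{E}:M\to L^\infty(B)$
commutes with the flows, so it maps $\cA$ into $C^\infty(B)$. Let $\cA_b$ be the
quotient of $\cA$ by the null ideal of the trace $a\mapsto\mathcal{E}(a)(b)$.
Elements which are linearly independent in $\cA_b$ remain so near $b$, since
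their Gram matrix is smooth. As $L^2(M)$ is finitely generated over
$L^\infty(B)$, it follows that $\cA_b$ is finite-dimensional. Each
$\theta\in\cF$ induces an isomorphism $\cA_{b\theta}\to\cA_b$. So the $\cA_b$ all
have the same dimension and form a smooth vector bundle with section space
$\cA$. The isomorphisms $\theta_s:\cA_{b\theta_s}\to\cA_b$, with $s\in\R^n$ as in
the proof of Proposition~\ref{P-manifold}, trivialize it locally as a bundle of
$C^*$-algebras.
\end{proof}

\section{The tower of symplectic fibrations}\label{S-tower}

Call a pair $(B,\rho)$ consisting of a base and a scale {\em admissible} if $B$
is classical at the scale $\rho$ and $\lim v_k(\rho_k)=0$. The one-point base is
admissible with $\rho_k=k(1+\|\Delta\|)$.

\begin{proposition}\label{P-moment}
Let $(B,\rho)$ be admissible, and suppose that the hypothesis of
Proposition~\ref{P-finite} fails. Then there are a scale $K$ with
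$\lim K_k/\rho_k=0$ and a $C^\infty(B,\R)$-linear map $\mu$ from $\fV(B)$ to the
self-adjoint part of the centre of $\cA$ such that
\begin{enumerate}
\item[(i)] $D_W=\lm_{\mu(W)}-\rmu_{\mu(W)}$ on $\bH_K$ for $W\in\fV(B)$,
\item[(ii)] $\delta_Y\mu(W)=\mu([Y,W])$ for $Y\in\fL(B)$ and $W\in\fV(B)$, and
\item[(iii)] the range of $\mu$ is not contained in $C(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K_k$ be the largest $R\in[1,\rho_k]$ with $v_k(R)\ge1/4$, or $1$ if there is
none. By hypothesis and a diagonal argument there is a scale $r$ with
$\lim r_k/\rho_k=0$ and $\lim v_k(r_k)>0$. By \eqref{E-v} and \eqref{E-half} we
have $\lim v_k(Rr_k)=1/2$ for some $R>0$. Hence $K$ is a scale and
$\lim v_k(K_k)\ge1/4$. Admissibility and \eqref{E-v} then force
$\lim K_k/\rho_k=0$.

By \eqref{E-half} and the maximality of $K_k$ we have $|q(b)\xi|\le1$ on
$\Gamma_K$. For vertical $W$ the number $\xi(W(b))$ does not change when $dg_b$ is
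added to $\xi$. By Lemma~\ref{L-modulate} all of its values on $\Gamma_K$ are
therefore attained at points with $|\xi|\le1$. Thus $D_W$ is bounded.

The algebra $L^\infty(B)$ is central in $\bM_K$ and is fixed by the groups
$e^{itD_Y}$. Approximating the coefficients of $W$ by simple functions, we see
that $e^{itD_W}$ acts on $\bM_K$ by automorphisms. Since $D_W$ is bounded, we can
write $iD_W=\int h(t)e^{itD_W}dt$ with $h$ integrable, so $iD_W$ is a bounded
$^*$-derivation of $\bM_K$. By the Kadison-Sakai theorem every such derivation of
a von Neumann algebra is inner \cite[Thm.\ 4.1.6]{Sa}. So there is a unique
self-adjoint $\mu(W)\in\bM_K$ with centre-valued trace zero such that
$D_W=[\mu(W),\cdot\,]$ on $\bM_K$. Uniqueness shows that $\mu$ is
$C^\infty(B,\R)$-linear. It also shows that $\mu(W)$ is fixed by $G$, because $G$
commutes with $D_W$. By \eqref{E-fixed}, $\mu(W)$ lies in the centre of $M$.

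Let $Y\in\ff$. As in \eqref{E-duhamel} we have, on $\bH_K$,
$$ \alpha^Y_tD_W\alpha^Y_{-t}-D_W=\int_0^t\alpha^Y_uD_{[Y,W]}\alpha^Y_{-u}\,du . $$
Since $[Y,W]$ and $[Y,[Y,W]]$ are vertical, applying this twice shows that
$\alpha^Y_tD_W\alpha^Y_{-t}-D_W-tD_{[Y,W]}$ has norm $O(t^2)$. On $\bM_K$ this
operator is the commutator with
$$ z=\alpha^Y_t\mu(W)-\mu(W)-t\mu([Y,W]) . $$
As $z$ has centre-valued trace zero, $\|z\|_2\le\sup_u\|[z,u]\|_2=O(t^2)$, the
supremum being over the unitaries of $\bM_K$. Thus
$\delta_Y\mu(W)=\mu([Y,W])$. By iteration $\mu(W)$ lies in the domain of every
power of $\Delta$, that is, in $\cA$. Since $[fY,W]=f[Y,W]$ for vertical $W$, we
obtain (ii).

The identity in (i) holds on $L^2(\bM_K)$. It extends to $\bH_K$ by
Lemma~\ref{L-bounded}, applied to the base given by the whole centre of $\cA$.
Finally, some $D_{W_j}$ is non-zero because $\lim v_k(K_k)\ge1/4$, while $B$ is
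classical at the scale $K$. This proves (iii).
\end{proof}

In this situation let $B'$ be the base defined by the algebra generated by
$C^\infty(B)$ and the functions $\theta\mu(W)$, for $\theta\in\cF$ and
$W\in\fV(B)$. The natural map $\pi:B'\to B$ is a submersion, since the $\delta_j$
span the tangent spaces of $B$, and so it is a smooth fibre bundle. The tangent
spaces to its fibres are spanned by the $\delta_W$ with $W\in\fV(B)$.

The generating functions separate the points of $B'$. The common kernel of their
differentials is $\cF$-invariant and so has constant rank, and by the constant
rank theorem this rank is zero. By compactness, finitely many of the generating
functions embed $B'$ in a Euclidean space.

\begin{lemma}\label{L-next}
There is a scale $\rho'\le K$ such that $(B',\rho')$ is admissible.
\end{lemma}

\begin{proof}
If $\lim r_k/K_k=0$, then $\bH_r$ is an $\cF$-invariant subspace of $\bH_K$ on
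which the operators $D_W$ of the scale $K$ vanish. By
Proposition~\ref{P-moment}(i), $B'$ is classical at every such scale $r$.

Write $q'$ and $v_k'$ for the objects attached to $B'$, and let $(b,b',\xi)$ be a
point of $\Gamma_K$ for this base. Then $\pi(b)=\pi(b')$. For $h=\theta\mu(W)$ we
have $\lm_h-\rmu_h=\theta D_W\theta^{-1}$, and so $|h(b)-h(b')|\lesssim|\xi|$ by
Lemma~\ref{L-sobolev}. Hence the distance from $b$ to $b'$ is $O(|\xi|)$.

Let $c$ be a unit vector in the range of $q'(b)$ and put
$W=\sum c_jW_j\in\fV(B)$. Then $W(\pi(b))=\sum c_jY_j$, so that
$$ c\cdot\xi=\mu(W)(b)-\mu(W)(b') , $$
and the vector field $\delta_W$ on $B'$ vanishes at $b$. For $W'\in\fV(B)$ we have
$\delta_{W'}\mu(W)=\mu([W',W])=-\delta_W\mu(W')$, which therefore vanishes at $b$.
So $b$ is a critical point of $\mu(W)$ on its fibre. It follows that
$|q'(b)\xi|\lesssim|\xi|^2$ on $\Gamma_K$. By \eqref{E-v} we get
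$\lim v_k'(\epsilon K_k)\lesssim\epsilon$, and we may take
$\rho_k'=\epsilon_kK_k$ with $\epsilon_k$ tending to zero sufficiently slowly.
\end{proof}

The next lemma is an algebraic form of minimal coupling \cite{GLS}, followed by
Thurston's argument \cite{Th}. We regard zero-dimensional manifolds as
symplectic.

\begin{lemma}\label{L-coupling}
There is a closed $2$-form on $B'$ which is non-degenerate on the fibres of
$\pi$. If $B$ admits a symplectic form, then so does $B'$.
\end{lemma}

\begin{proof}
The quotient $\fL(B)/\fV(B)$ is the projective module of vector fields on $B$.
So $\mu$ extends to a $C^\infty(B,\R)$-linear map $\vartheta$ from $\fL(B)$ to
$C^\infty(B',\R)$. The expression
$$ \Omega(Y,Z)=\delta_Y\vartheta(Z)-\delta_Z\vartheta(Y)-\vartheta([Y,Z]) $$
is $C^\infty(B,\R)$-bilinear, and Proposition~\ref{P-moment}(ii) gives
$\Omega(W,Z)=\delta_W\vartheta(Z)$ for vertical $W$. If the vector field
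$\delta_Y$ vanishes at $b\in B'$, then $Y$ agrees at $\pi(b)$ with a vertical
element, and so $\Omega(Y,Z)(b)=0$ for all $Z$. Hence $\Omega$ defines a $2$-form
on $B'$. It is closed because it is a Chevalley-Eilenberg coboundary and the
$\delta_Y$ span the tangent spaces.

On the fibres we have $\Omega(W,W')=\delta_W\mu(W')=\mu([W,W'])$. By
Proposition~\ref{P-moment}(ii) and the Jacobi identity this fibrewise form is
invariant under the flows, and hence so is its kernel. A vector in the kernel
annihilates every $\mu(W')$. By invariance it annihilates all of the generating
functions, so it is zero. Finally, if $\omega$ is a symplectic form on $B$, then
$\Omega+R\pi^*\omega$ is non-degenerate for large $R$.
\end{proof}

\begin{theorem}\label{T-structure}
The algebra $\cA$ is the algebra of smooth sections of a bundle of full matrix
algebras over a closed connected manifold $B$ which admits a symplectic form.
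More precisely, there is a tower of $\cF$-equivariant fibre bundles
$$ B\to B_s\to B_{s-1}\to\cdots\to B_0=\{\text{point}\} $$
in which the first map is a finite covering and each $B_i\to B_{i-1}$ has
symplectic fibres, with a moment map as in Proposition~\ref{P-moment} at a scale
$K^{(i)}$. These scales satisfy $\lim K^{(i+1)}_k/K^{(i)}_k=0$.
\end{theorem}

\begin{proof}
Let $B$ be the base given by the centre of $\cA$. Starting from the point, we
apply Proposition~\ref{P-moment} and Lemma~\ref{L-next} to obtain
$B_{i+1}=B_i'$ for as long as the hypothesis of Proposition~\ref{P-finite} fails
for $B_i$. Suppose that this went on forever. Since $\dim B_i\le\dim B$, from
some index $l$ on the maps $B_{i+1}\to B_i$ would be coverings, of degree at
least two by Proposition~\ref{P-moment}(iii). But the degree of $B_i\to B_l$ is
at most the number of components of a fibre of $B\to B_l$.

So Proposition~\ref{P-finite} applies to some $B_s$. Then $B\to B_s$ is a finite
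covering and $\cA$ is the section algebra of a bundle of full matrix algebras
over $B$. By Lemma~\ref{L-coupling} and induction $B_s$ admits a symplectic form,
and hence so does $B$.
\end{proof}

\section{Convergence for complete distance}\label{S-conv}

Recall that $\dist_s(A,A_k)$ is the infimum, over the Lip-norms on the direct sum
which induce the given ones, of the supremum over $n$ of the Hausdorff distances
between the spaces of unital completely positive (u.c.p.) maps into $M_n$
\cite[Sect.\ 3]{Ke}. Such Lip-norms can be obtained from bridges
\cite[Thm.\ 5.2]{R1}.

\begin{theorem}\label{T-conv}
We have $\lim\dist_s((A_k,L),(A,L))=0$. Consequently every sequence of bounded
geometry has a subsequence which converges for complete distance to the algebra
of continuous sections of a bundle of matrix algebras over a closed symplectic
manifold.
\end{theorem}

\begin{proof}
Let $\epsilon>0$. By Lemma~\ref{L-lip} there is a $t>0$ with
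$\|e^{-t\Delta}a-a\|<\epsilon/4$ whenever $L(a)\le1$. By
Theorem~\ref{T-structure} the algebra $A$ is separable and nuclear, so the
Choi-Effros theorem \cite{CE} lifts its inclusion in the $C^*$-algebra
ultraproduct to u.c.p.\ maps $\varphi_k:A\to A_k$. Define completely positive
maps $\psi_k:A_k\to M$ by
$$ \tau(\psi_k(x)a)=\tau\big(x\,\varphi_k(e^{-t\Delta}a)\big),\qquad a\in L^1(M). $$
They send the unit balls into a fixed bounded subset of $\cA$. If $(x_k)$
represents $x\in A$, then $\psi_k(x_k)\to e^{-t\Delta}x$ weakly, and hence in
norm. In particular $\psi_k(1)\to1$, and after conjugating by $\psi_k(1)^{-1/2}$
we may assume that $\psi_k$ is unital. Put
$$ N(a,x)=\epsilon^{-1}\max\big(\|\varphi_k(a)-x\|,\|a-\psi_k(x)\|\big) . $$
We claim that for most $k$ this is a bridge, that is, every element of either
algebra with $L\le1$ has a partner in the other with $L\le1$ and $N\le1$.

The $\delta_j$ are first-order differential operators with scalar principal
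symbols which span the tangent spaces of $B$. So by Friedrichs mollification the
elements of $\cA$ with $L<1$ are dense in $\{L\le1\}$. By Lemma~\ref{L-lip}
finitely many of them are $\epsilon/4$-dense modulo scalars. If $a$ is one of
these and $(a_k)$ is a smooth self-adjoint lift, then $L(a_k)\to L(a)<1$,
$\varphi_k(a)-a_k\to0$, and $\psi_k(a_k)\to e^{-t\Delta}a$. This gives partners
for the elements of $A$.

Suppose that for most $k$ some $x_k\in A_k$ with $L(x_k)\le1$ has no partner. We
may assume that $\tau(x_k)=0$. By Proposition~\ref{P-embed} the sequence $(x_k)$
is a uniform limit of smooth sequences. So it represents an element $a\in A$ with
$L(a)\le1$, and $\lim N(a,x_k)\le1/4$. This contradiction proves the claim.

Thus $\max(L(a),L(x),N(a,x))$ is a Lip-norm on the direct sum inducing the given
ones. For it, any u.c.p.\ map $\eta:A_k\to M_n$ is within $\epsilon$ of
$\eta\circ\varphi_k$, and any u.c.p.\ map $\eta:A\to M_n$ is within $\epsilon$ of
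$\eta\circ\psi_k$.
\end{proof}

Lip-normed unital $C^*$-algebras at complete distance zero are isomorphic by a
map preserving the Lip-norms \cite[Sect.\ 4]{Ke}. We therefore obtain the
following.

\begin{corollary}
No infinite-dimensional simple unital $C^*$-algebra, with any Lip-norm, is a
limit of matrix algebras of bounded geometry. Neither is $C(B)\otimes M_n$ when
$B$ is a closed manifold with no symplectic form, such as $S^4$.
\end{corollary}

\section{Berezin-Toeplitz quantization}\label{S-BT}

Let $B$ be a closed connected manifold of dimension $2n>0$ which admits a
symplectic form. After perturbing and rescaling we may take the form to be
integral. Choose a compatible almost complex structure, with distance function
$d$, and a prequantum line bundle $E$. Let $H_k\subset L^2(B,E^{\otimes k})$ be
the space of bound states of the renormalized Bochner Laplacian, let $P_k$ be the
projection onto it, and put $A_k=\operatorname{End}(H_k)$ and $T(g)=P_kgP_k$. We
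use the following facts from \cite{MM,ILMM,Ko}.
\begin{enumerate}
\item[(T1)] For smooth $f$ and $g$ the product $T(f)T(g)$ has an asymptotic
expansion $\sum_lk^{-l}T(C_l(f,g))$ in norm, where the $C_l$ are bidifferential,
$C_0(f,g)=fg$, and $C_1(f,g)-C_1(g,f)=i\{f,g\}$.
\item[(T2)] The kernel of $P_k$ satisfies
$|P_k(x,y)|\le C_lk^n(1+\sqrt k\,d(x,y))^{-l}$ for every $l$.
\item[(T3)] In normal coordinates dilated by $\sqrt k$, with $E$ trivialized by
radial parallel transport, $k^{-n}P_k$ converges locally uniformly to the kernel
of the projection $\Pi$ of $L^2(\mathbb{C}^n)$ onto Fock space, uniformly in the
centre of the coordinates.
\end{enumerate}
Take an embedding $f=(f_1,\dots,f_m):B\to\R^m$ and set $X_j=kT(f_j)$, as is usual
in the physics literature (see \cite{AIK}). By (T1) we have
$\delta_jT(g)=T(V_jg)+O(1/k)$, where $V_j$ is, up to sign, the Hamiltonian vector
field of $f_j$. The $V_j$ span the tangent spaces. If $\phi^j_t$ is the flow of
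$V_j$, then integration gives
\begin{equation}\label{E-egorov}
\alpha^j_tT(g)=T(g\circ\phi^j_t)+O(1/k)\qquad(|t|\le1).
\end{equation}
The errors are uniform on bounded subsets of $C^\infty(B)$ by the uniform
boundedness principle. By (T2) and the Schur test we also have
\begin{equation}\label{E-schur}
\|[g,P_k]\|\lesssim k^{-1/2}\operatorname{Lip}(g) .
\end{equation}
Let $e_b$ be the unit vector proportional to $P_k(\cdot,b)$, and let
$\sigma(a)(b)=\langle ae_b,e_b\rangle$ be the Berezin symbol of $a\in A_k$.

\begin{lemma}\label{L-local}
Let $a_k\in A_k$ be self-adjoint with $\|a_k\|\le1$ and $L(a_k)=o(\sqrt k)$. Then
$\|a_k-T\sigma(a_k)\|\to0$, and
$\|\sigma(\alpha^j_ta_k)-\sigma(a_k)\circ\phi^j_t\|_\infty\to0$ uniformly for
$|t|\le1$.
\end{lemma}

\begin{proof}
Say that bounded vectors $u_k\in H_k$ are {\em concentrated} at points $b_k$ if
$k\int d(\cdot,b_k)^2|u_k|^2$ is bounded. We claim that then both
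$\langle a_ku_k,u_k\rangle$ and $\langle T\sigma(a_k)u_k,u_k\rangle$ are equal to
$\sigma(a_k)(b_k)\|u_k\|^2+o(1)$.

Work in the dilated coordinates at $b_k$ and pass to a subsequence. By (T2) and
(T3), the $u_k=P_ku_k$ converge in norm to a vector in Fock space, and the $a_k$
converge weakly to an operator $a$ on it. The vector $e_b$ at the point with
coordinate $w$ converges, for a suitable choice of phase, to the coherent state
$e_w$. Its image under $\sqrt k(T(f_j)-f_j(b_k))$ converges to $\Pi(z_je_w)$,
where the linear forms $z_j$ are the limits of the $df_j$ and so span all real
linear forms. Since $\sqrt k[T(f_j),a_k]\to0$, the operator $a$ commutes with the
annihilation operators, in the sense of forms on coherent states. Hence
$ae_w\in\mathbb{C}e_w$ for all $w$. As $a$ is self-adjoint and no two coherent
states are orthogonal, $a$ is a scalar. The symbols $\sigma(a_k)$ converge
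pointwise to this scalar in the dilated coordinates, and the claim follows.

By \eqref{E-egorov}, applied to $g=|f-f(\phi^j_t(b))|^2$, the vector
$e^{-itX_j}e_b$ is concentrated at $\phi^j_t(b)$. This gives the second
assertion.

For the first, regard $y=a_k-T\sigma(a_k)$ as an operator on
$L^2(B,E^{\otimes k})$. By \eqref{E-schur} we have $\|[f_j,y]\|\lesssim k^{-1/2}$.
Take a real $\chi\in C_c^\infty(\R^m)$ with $\int\chi^2=1$ and put
$\chi_z=\chi(\sqrt kf/R-z)$. Then $\int\chi_zy\chi_z\,dz$ is the average of
$\Ad(e^{is\cdot\sqrt kf/R})(y)$ against a density proportional to
$|\hat\chi(s)|^2$, and so it equals $y+O(1/R)$. For fixed $R$, the image under
$P_k$ of a unit vector supported in the support of $\chi_z$ is concentrated, by
(T2). So the claim shows that $\|\int\chi_zy\chi_z\,dz\|\to0$. Now let
$R\to\infty$.
\end{proof}

\begin{theorem}\label{T-BT}
After discarding finitely many $k$, the matrices $X_j=kT(f_j)$ have bounded
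geometry. They converge for complete distance to $C(B)$ with the Lipschitz
semi-norm of the Riemannian metric whose inverse is $\sum_jV_j\otimes V_j$. Every
Riemannian metric on $B$ arises in this way.
\end{theorem}

\begin{proof}
By (T1), $\delta_Y=i[kT(f_Y)+O(1),\cdot\,]$ for a smooth function $f_Y$, which we
write as $F\circ f$ with $F\in C_c^\infty(\R^m)$. By \eqref{E-schur} we have
$\|T(g)T(h)-T(gh)\|\lesssim k^{-1}\operatorname{Lip}(g)\operatorname{Lip}(h)$,
and so Duhamel's formula gives $T(e^{is\cdot f})=e^{is\cdot X/k}+O(|s|^2/k)$.
Hence, with a suitable normalization of the Fourier transform,
$$ kT(f_Y)=k\int\hat F(s)e^{is\cdot X/k}\,ds+O(1) . $$
Since $k\|[e^{is\cdot X/k},a]\|_2\le\|[s\cdot X,a]\|_2$, we obtain (1). The same
argument gives $\|\delta_Ya\|\lesssim\|a\|+L(a)$.

If (2) failed, then along a subsequence there would be self-adjoint $a_k$ with
$\|a_k\|=1$, $\tau(a_k)=0$, and $L(a_k)\to0$. Any two points of $B$ are joined by
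a bounded number of flow segments $\phi^j_t$ with $|t|\le1$. So
Lemma~\ref{L-local} would make $\sigma(a_k)$, and then $a_k$, asymptotically
scalar, which is absurd.

For (3), put $h=k^{-1/4}$ and $\Psi=\int g(s)\theta_{hs}\,ds$, where $g$ is a
smooth compactly supported probability density. The operator norm version of
\eqref{E-theta} and an integration by parts give
$L(\Psi a)\lesssim hL(a)+\|a\|/h$. Since $L(a)\lesssim k\|a\|$, we get
$L(\Psi^3a)\lesssim k^{1/4}\|a\|$. By Lemma~\ref{L-local} the maps
$$ a\mapsto(1-T\sigma)\Psi^3a,\qquad
a\mapsto\sigma(\alpha^j_t\Psi^3a)-\sigma(\Psi^3a)\circ\phi^j_t $$
tend to zero as operators on $L^\infty$. They are uniformly bounded on $L^1$,
because $P_k(b,b)$ and $\dim H_k$ are both comparable to $k^n$. By interpolation
they tend to zero on $L^2$. Also $\|\Psi^3a-a\|_2\lesssim h\|\Lambda a\|_2$. So,
uniformly for $\|\Lambda a\|_2\le1$ and $|t|\le1$,
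$$ \|a-T\sigma(a)\|_2\to0,\qquad
\|\sigma(a)\circ\phi^j_t-\sigma(a)\|_2\lesssim|t|+o(1) . $$
By the Kolmogorov-Riesz criterion, for every $\epsilon>0$ there is a finite set
$S\subset C^\infty(B)$ such that, for large $k$, the ball
$\{\|\Lambda a\|_2\le1\}$ lies within $\epsilon$ of $T(S)$ in $L^2$. This implies
(3).

It also shows that, for any ultrafilter, the homomorphism $C^\infty(B)\to\cA$
defined by $T$ has dense range in $L^2(M)$. This homomorphism carries the
normalized Liouville measure to $\tau$ and $V_j$ to $\delta_j$. Hence
$M=L^\infty(B)$ and $\cA=C^\infty(B)$, and Theorem~\ref{T-conv} gives the
convergence. Finally, the Poisson tensor carries $\sum df_j\otimes df_j$ to
$\sum V_j\otimes V_j$, and by Nash's embedding theorem the former can be any
Riemannian metric.
\end{proof}

When the limit algebra in Theorem~\ref{T-conv} is commutative, its Lip-norm is
the Lipschitz semi-norm of the Riemannian metric with inverse
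$\sum\delta_j\otimes\delta_j$. We have thus proved the following.

\begin{corollary}
Let $B$ be a compact metric space. Then $C(B)$, with its Lipschitz semi-norm, is
a limit for complete distance of matrix algebras of bounded geometry if and only
if $B$ is a closed connected Riemannian manifold which admits a symplectic form.
\end{corollary}

\begin{question}
Does condition (3) of Definition~\ref{D-bg} follow from (1) and (2)? How much of
Theorem~\ref{T-structure} survives if (1) is imposed only on the commutators
$[X_i,X_j]$?
\end{question}

\end{document}
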